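\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sub-lemma}
\newtheorem{subsublem}[thm]{Sub-sub-lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title{\textbf{Morita equivalence of smooth and proper dg-algebras is undecidable}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\def\abstractname{R\'esum\'e}
\begin{abstract}
Aucun algorithme ne d\'ecide si deux dg-alg\`ebres propres et lisses sur $\Q$ sont Morita-\'equivalentes. Les exemples sont g\'eom\'etriques, et l'isomorphisme et l'\'equivalence d\'eriv\'ee des vari\'et\'es projectives lisses sont eux aussi ind\'ecidables. Il en va de m\^eme de la descente de $\Q(i)$ \`a $\Q$ \`a \'equivalence de Morita pr\`es.
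\end{abstract}

\def\abstractname{Abstract}
\begin{abstract}
No algorithm decides whether two smooth and proper dg-algebras over $\Q$ are Morita equivalent. The examples are geometric, and isomorphism and derived equivalence of smooth projective varieties are undecidable as well. So is descent from $\Q(i)$ to $\Q$ up to Morita equivalence.
\end{abstract}

\bigskip

\textbf{MSC classification:} 16E45, 14F08, 14J50, 03D35

\bigskip

This note takes up the classification problem that lies behind \cite{to}. There To\"en shows that a smooth and proper dg-algebra always comes from a finitely generated ring, as a first step towards a moduli theory of these algebras. Such an algebra can be described by finitely many data. One may therefore hope to classify them up to Morita equivalence, which is the notion of isomorphism in noncommutative geometry. We prove that no algorithm can do this. There is even one smooth and proper dg-algebra over $\Q$ that cannot be recognized among the members of one algebraic family. Nor can one decide whether the ring of definition can be made smaller, up to Morita equivalence.

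The members of our family are derived categories of varieties, and these varieties are isomorphic whenever they are derived equivalent. So we also obtain a negative solution of the \emph{isomorphism problem for algebraic varieties} over $\overline{\Q}$, already for smooth projective varieties defined over $\Q$. This problem is listed as open in Poonen's survey \cite{po2}, and I know of no earlier solution. It has a positive answer for curves, for smooth varieties with big canonical or anticanonical bundle, and for K3 surfaces with finite automorphism group \cite{ya}. The closest negative results I know are these two. Poonen \cite{po1} shows that one cannot decide whether some automorphism of a variety moves a given point into a given subvariety. Manolescu and Rozenblyum \cite{mr} prove undecidability of Morita equivalence for semifree dg-algebras, where properness is not required. On the side of finiteness, Anel and To\"en \cite{at} show that a variety has only countably many Fourier--Mukai partners. Theorem \ref{t1} shows that a derived equivalence class can meet a family in a countable set that is not recursive.

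Several ideas below are borrowed. Lesieutre \cite{le}, followed by Dinh and Oguiso \cite{do}, cut down automorphism groups by using their action on an invariant rational curve and blowing up. The encoding of a word problem in a fibre product is due to Mihailova \cite{mi}, and the wreath product argument is that of \cite{nn}. The three involutions of a surface of degree $(2,2,2)$ are classical (see \cite{co}). Our passage from derived equivalences to birational maps adapts \cite{bo,ka}. The new ingredient is a cyclic chain of K3 surfaces. Each surface carries a group with only three generators, but the chain can encode arbitrarily many relations. The varieties obtained have a fixed, very large dimension. They are all birational to one another, so we prove nothing about the birational equivalence problem. \\

We refer to \cite{to,tv} for smooth and proper dg-algebras. We write $D(X)$ for the bounded derived category of a smooth projective variety $X$. Equivalences are exact and linear over the ground field. Let $R$ be the ring of functions on the affine $\Q$-scheme $\PGL_2$. For an $R$-scheme $\mathcal X$, an $R$-dg-algebra $\mathcal A$ and a point $\gamma$ of $\PGL_2$ with values in a field, we write $X_\gamma$ and $A_\gamma$ for the (derived) fibres at $\gamma$. Our main result is the following.

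\begin{thm}\label{t1}
There exist a smooth projective morphism $\mathcal X\to \PGL_2$ over $\Q$ with geometrically connected fibres, a smooth and proper $R$-dg-algebra $\mathcal A$, and a subgroup $M\subset \PGL_2(\Z)$, with the following properties.
\begin{enumerate}
\item No algorithm decides whether an element of $\PGL_2(\Z)$ belongs to $M$.
\item If $\gamma\in M$, then $X_\gamma$ is isomorphic to $X_1$ over $\Q$, and $A_\gamma$ is Morita equivalent to $A_1$ over $\Q$.
\item If $\gamma\in \PGL_2(\C)$ is not in $M$, then, over $\C$, the categories $D(X_\gamma)$ and $D(X_1)$ are not equivalent, and $A_\gamma$ is not Morita equivalent to $A_1$.
\end{enumerate}
\end{thm}

Apart from elementary properties of K3 surfaces, the proof uses the following published results.

\begin{enumerate}
\item[F1] There is a finitely presented group with unsolvable word problem (Novikov and Boone, see \cite[Ch. 12]{ro}).

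\item[F2] Consider a hyperbolic triangle whose angles are $0$ or $\pi/2$. The reflections in its sides generate a discrete group. The defining relations say that they are involutions, and that two of them commute when their sides meet at a right angle (Poincar\'e, see \cite[Ch. 7]{ra}).

\item[F3] Let $V\subset\PP^N_\C$ be a normal projective threefold with rational singularities, such that $\omega_V(1)$ is globally generated. For a very general hyperplane section $S$, the map $\mathrm{Cl}(V)\to\mathrm{Cl}(S)$ is an isomorphism \cite[Thm. 1]{rs}.

\item[F4] Consider a smooth projective family over a dense open subset $B$ of an affine space over $\Q$. The points $b\in B(\Q)$ whose fibre has the same geometric Picard number as the very general complex fibre are Zariski dense (see \cite[\S 5]{an}). We recall why. Outside a thin set of points $b$, the Galois group of $\Q$ maps onto the $\ell$-adic monodromy group \cite[\S 10.6]{se}. A divisor class on such a fibre then has a finite monodromy orbit. So it remains of type $(1,1)$ on every fibre, by the theorem of the fixed part \cite[\S 4.1]{de}.

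\item[F5] A birational map between smooth projective varieties with trivial canonical bundle is an isomorphism in codimension one, hence an isomorphism in the case of surfaces. A numerically trivial divisor that is exceptional for a birational morphism of smooth projective varieties is zero \cite[3.52, 3.39]{km}.

\item[F6] Let $\Phi:D(X)\to D(X')$ be an equivalence, with $X$ and $X'$ smooth, projective and connected over $\C$ (see \cite[Ch. 4--6]{hu}, and also \cite{td} for (b)).
\begin{enumerate}
\item $\Phi$ has a kernel $\mathcal P$, and $\mathcal P\otimes pr_1^*\omega_X\simeq\mathcal P\otimes pr_2^*\omega_{X'}$. In particular $\Phi$ commutes with tensoring by the canonical bundles.
\item There is an isomorphism $s\mapsto s'$ from $H^0(X,\omega_X)$ to $H^0(X',\omega_{X'})$ such that $\Phi$ carries $s:\mathcal G\to\mathcal G\otimes\omega_X$ to $s':\Phi\mathcal G\to\Phi\mathcal G\otimes\omega_{X'}$ for every $\mathcal G$.
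\item An object with endomorphism ring $\C$ has connected support. If this support is a point $x$ and the object has no negative self-extensions, it is a shift of $\OO_x$.
\item If $\Phi(\OO_x)$ is a shift of some $\OO_y$, then there is a birational map $X\dashrightarrow X'$ whose graph lies in the support of $\mathcal P$ \cite[Cor. 6.14]{hu}.
\end{enumerate}

\item[F7] For a smooth projective $R$-scheme $\mathcal X$ there is a smooth and proper $R$-dg-algebra $\mathcal A$ such that the dg-categories of perfect complexes over $A_\gamma$ and over $X_\gamma$ are equivalent for all $\gamma$. A smooth and proper dg-algebra is a homotopy retract of a semifree dg-algebra with finitely many generators (see \cite{bv}, and \cite[Lem. 3.27, Cor. 2.13, Prop. 2.2]{tv}).
\end{enumerate}

We now begin the proof of Theorem \ref{t1}. Its first half turns certain systems of equations in groups into varieties. Put
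$$W:=\langle a,b,c\mid a^2=b^2=c^2=1\rangle .$$
A homomorphism $\rho:W\to\PGL_2(\Q)$ is \emph{admissible} if $\rho(a)$, $\rho(b)$, $\rho(c)$ are represented by three linearly independent matrices of trace zero. A \emph{chain} of length $m$ is a sequence $(\rho_j,\tau_j)_{1\le j\le m}$ of pairs of admissible homomorphisms. A \emph{solution} of the chain is an element $(w_j)\in W^m$ such that
$$\tau_j(w_j)=\rho_{j+1}(w_{j+1})\qquad (1\le j<m).$$
The \emph{ends} of this solution are the pair $(\rho_1(w_1),\tau_m(w_m))$. Solutions form a group. Their ends form a subgroup of $\PGL_2(\Q)^2$, which we call the \emph{relation} of the chain. Concatenating chains composes their relations, and reversing a chain transposes its relation.

\begin{lem}\label{l1}
Consider a chain of length $m\ge 2$, with relation $\Pi$. There is a smooth projective morphism $\mathcal X\to\PGL_2$ over $\Q$, with geometrically connected fibres, such that the following hold.
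\begin{enumerate}
\item The group of solutions acts on the $\Q$-scheme $\mathcal X$. A solution with ends $(g,g')$ lifts the map $\gamma\mapsto g\gamma g'^{-1}$.
\item If $\gamma,\gamma'\in\PGL_2(\C)$ and $D(X_\gamma)\simeq D(X_{\gamma'})$, then $\gamma'=g\gamma g'^{-1}$ for some $(g,g')\in\Pi$.
\end{enumerate}
\end{lem}

\textit{Proof of Lemma \ref{l1}:} Each pair in the chain will be represented by a surface.

\begin{sublem}\label{sl1}
There are K3 surfaces $S_1,\dots,S_m$ over $\Q$, each with an action of $W$, having the following properties.
\begin{enumerate}
\item $S_j$ contains two disjoint $W$-stable curves $E_j$ and $F_j$. They are identified with $\PP^1_\Q$ in such a way that $W$ acts on them through $\rho_j$ and $\tau_j$ respectively.
\item If an isomorphism $S_j\to S_l$ over $\C$ carries $E_j\cup F_j$ onto $E_l\cup F_l$, then $j=l$ and the isomorphism is given by an element of $W$.
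\end{enumerate}
\end{sublem}

We grant this for the moment and deduce the lemma. Let $Y:=S_1\times\dots\times S_m$, and read indices modulo $m$. Given $\gamma$, put $\gamma_m:=\gamma$ and $\gamma_j:=1$ for $j<m$. Define smooth subvarieties of $Y$ by
$$Z_0:=E_1\times\dots\times E_m,$$
$$Z_j:=\{z\in Y\mid z_j\in F_j,\ z_{j+1}\in E_{j+1},\ z_{j+1}=\gamma_j(z_j)\}\qquad(1\le j\le m).$$
They have codimensions $m$ and $3$. Since $E_j\cap F_j=\emptyset$, the subvariety $Z_0$ meets none of the others, and $Z_j$ does not meet $Z_{j+1}$. Hence the $Z_j$ passing through a given point involve disjoint sets of factors of $Y$.

Let $\mathcal X$ be the blow-up of $Y\times\PGL_2$ along the union of these subvarieties, formed with the universal $\gamma$. Locally it is a product of blow-ups along smooth centres. It is therefore smooth and projective over $\PGL_2$, and $X_\gamma$ is the blow-up of $Y$ along $Z_0\cup\dots\cup Z_m$. An element $(w_j)\in W^m$ carries each $Z_j$ formed with $\gamma$ to the corresponding $Z_j$ formed with $\gamma'$ if and only if
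\begin{equation}\label{e1}
(w_j)\text{ is a solution,}\quad\text{and}\quad\gamma'=\rho_1(w_1)\,\gamma\,\tau_m(w_m)^{-1}.
\end{equation}
This gives the first assertion.

For the second, we work over $\C$. Put $X:=X_\gamma$ and $X':=X_{\gamma'}$, and let $\Phi:D(X)\to D(X')$ be an equivalence. The space $H^0(X,\omega_X)$ is spanned by a section $s$ with divisor
$$\Delta=(m-1)D_0+2(D_1+\dots+D_m),$$
where $D_j$ is the exceptional divisor over $Z_j$. Let $s'$ correspond to $s$ as in F6(b), and let $\Delta'$ be its divisor.

We will use the following remark twice. If $\mathcal G\otimes\mathcal L\simeq\mathcal G$ for a line bundle $\mathcal L$, then $\mathcal L$ has degree zero on every curve in the support of $\mathcal G$. Indeed, some cohomology sheaf of $\mathcal G$ has positive rank on the normalization of the curve, and the degree of its torsion-free part is unchanged by tensoring with $\mathcal L$.

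\medskip

We first show that $\Phi$ gives a birational map. The conormal bundle of $Z_0$ is $\bigoplus_j pr_j^*\OO(2)$. Its sections generate $\OO(-D_0)|_{D_0}$ and define a morphism $\nu:D_0\to\PP^{3m-1}$. This morphism sends the normal direction $(n_1:\dots:n_m)$ at $(z_1,\dots,z_m)$ to $(n_1z_1^2:\dots:n_mz_m^2)$, where $z_j^2$ denotes the Veronese image of $z_j$. Choose $x\in D_0$ with all $n_j\ne0$. Then $\nu^{-1}(\nu(x))=\{x\}$, so $\nu$ contracts no curve through $x$. Since $D_0$ is a connected component of the support of $\Delta$, every curve through $x$ in this support has negative degree for $\omega_X$.

Choose $y$ in the support of $\Phi(\OO_x)$, and put $\mathcal G:=\Phi^{-1}(\OO_y)$. The section $s$ acts by zero on $\OO_x$. By F6(b), $s'$ acts by zero on $\Phi(\OO_x)$, so $s'(y)=0$. By F6(b) again, $s$ acts by zero on $\mathcal G$, so $\mathcal G$ is supported on $\Delta$. Its support contains $x$, because
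$$\mathrm{Hom}^*(\OO_x,\mathcal G)=\mathrm{Hom}^*(\Phi(\OO_x),\OO_y)\neq0.$$
By F6(a) we have $\mathcal G\otimes\omega_X\simeq\mathcal G$. The remark then shows that no curve in the support of $\mathcal G$ passes through $x$. By F6(c), $\mathcal G$ is a shift of $\OO_x$. Now F6(d) gives a birational map $X\dashrightarrow X'$ whose graph lies in the support of the kernel $\mathcal P$. It induces a birational self-map $\phi$ of $Y$.

\medskip

Next we show that $\phi$ is a product of isomorphisms between the factors. By F5, $\phi$ is an isomorphism in codimension one. The pull-back by $\phi$ of a very ample line bundle has the form $\mathcal L_1\boxtimes\dots\boxtimes\mathcal L_m$, because $H^1(S_j,\OO)=0$, and its linear system has no fixed component. So no $|\mathcal L_j|$ has a fixed component, and each $\mathcal L_j$ is nef. The same applies to $\phi^{-1}$. Thus $\phi^*$ preserves the nef cone, hence the ample cone, and $\phi$ is an automorphism.

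The holomorphic $2$-forms on $Y$ with square zero are exactly those pulled back from a single factor. So $\phi$ permutes these $m$ lines of forms. The kernel of the $j$-th form is the tangent bundle along the fibres of $pr_j$. It follows that $\phi$ is a product of isomorphisms $\phi_j:S_j\to S_{\pi(j)}$, for some permutation $\pi$.

\medskip

Finally we compare the centres. Let $\widetilde X$ be a resolution of the closure of the graph of $X\dashrightarrow X'$, with projections $p$ and $p'$. By F6(a) and the remark, $p^*\Delta-p'^*\Delta'$ is numerically trivial. As $\phi$ is an automorphism, this divisor is exceptional over $Y$. It is therefore zero by F5. Taking images in $Y$, we find that $\phi$ carries the union of the centres for $\gamma$ onto the union of the centres for $\gamma'$.

The centres are the irreducible components of these unions. The curves that occur as their projections to $S_j$ are exactly $E_j$ and $F_j$. By Sub-lemma \ref{sl1}, $\pi$ is the identity and each $\phi_j$ is given by some $w_j\in W$. For $j\geq 1$, $Z_j$ is the only centre that projects onto $F_j$. So $\phi$ respects the numbering of the centres, and (\ref{e1}) holds. This is the second assertion. \\

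\textit{Proof of Sub-lemma \ref{sl1}:} Fix a pair $(\rho,\tau)$ of admissible homomorphisms. Let $v_1,v_2,v_3$ be matrices of trace zero representing $\rho(a),\rho(b),\rho(c)$, and put
$$q(x):=\det(x_1v_1+x_2v_2+x_3v_3).$$
This quadratic form is nondegenerate, and it is nonzero on each basis vector $e_i$. The conic $q=0$ consists of the nilpotent matrices up to scalars. Taking kernels identifies it with $\PP^1_\Q$. Conjugation by $v_i$ is minus the $q$-orthogonal reflection along $e_i$. So these three reflections act on the conic as $\rho(a),\rho(b),\rho(c)$.

Define $q'$ from $\tau$ in the same way, and let $\hat q(x):=(x_1x_2x_3)^2q'(x_1^{-1},x_2^{-1},x_3^{-1})$. Consider the polynomials
$$f=\lambda\, q(x)+\sum_\alpha C_\alpha x^\alpha+\mu\,\hat q(x),$$
where $\alpha$ runs through $(1,1,1)$ and the six permutations of $(2,1,0)$. They define a linear system of surfaces $\overline S$ of degree $(2,2,2)$ in $(\PP^1)^3$.

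Write $o=(0,0,0)$ and $o'=(\infty,\infty,\infty)$. The seven monomials $x^\alpha$ vanish together only on the six coordinate lines through $o$ or $o'$. On each of these lines, $q$ or $\hat q$ vanishes only at $o$ or $o'$. By Bertini's theorem, a general $\overline S$ is smooth away from $o$ and $o'$. At these two points it has nodes, with tangent cones $q=0$ and $q'=0$. Its minimal resolution $S$ is a K3 surface. Let $E$ and $F$ be the two exceptional conics.

Forgetting $x_i$ gives a map of degree two from $\overline S$ to $(\PP^1)^2$. Its covering involution $\sigma_i$ is regular on $S$ by F5. We let $a,b,c$ act by $\sigma_1,\sigma_2,\sigma_3$. Write $f=f_2x_i^2+f_1x_i+f_0$, with $f_0,f_1,f_2$ independent of $x_i$. Then $f_2(o)\neq0$, and near $o$ the involution is $x_i\mapsto -x_i-f_1/f_2$. Its derivative at $o$ is the $q$-orthogonal reflection along $e_i$. Hence $W$ preserves $E$ and acts on it through $\rho$. In the coordinates $x_i^{-1}$, the same computation shows that $W$ acts on $F$ through $\tau$. This is property (1).

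\begin{subsublem}\label{ssl}
For very general complex parameters $(\lambda,C_\alpha,\mu)$, the Picard number of $S$ is at most $5$.
\end{subsublem}

\textit{Proof of Sub-sub-lemma \ref{ssl}:} The seven monomials $z_\alpha=x^\alpha$ embed in $\PP^6$ the del Pezzo surface $\Sigma$ obtained by blowing up the three coordinate points of $\PP^2$. The sextic $q\hat q$ can be written as a quadratic form $B(z)$. Its divisor on $\Sigma$ is the sum of two distinct smooth rational curves. One is the conic $q=0$, and the other is the Cremona transform of the conic $q'=0$.

In $\PP^8$, with coordinates $(u,v,z)$, consider the cone over $\Sigma$ with vertex the line $z=0$. Let $V$ be its intersection with the quadric $uv=B(z)$. The surface $\Sigma$ is arithmetically Gorenstein with $\omega_\Sigma=\OO(-1)$. So the cone has dualizing sheaf $\OO(-3)$, and $V$ is Gorenstein with $\omega_V=\OO(-1)$.

The threefold $V$ has two points with $z=0$. Near each of them it is the affine cone over $\Sigma$. Its other singular points are given by $u=v=0$ over the finitely many intersection points of the two curves, and they are of type $cA$. Thus $V$ is normal with rational singularities, and F3 applies.

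The open subset $u\ne0$ of $V$ is the affine cone over $\Sigma$. Its class group is $\mathrm{Pic}(\Sigma)/\Z\,[\OO(1)]$, which has rank $3$. The divisor $u=0$ has two irreducible components. Hence $\mathrm{Cl}(V)$ has rank at most $5$.

The map $x\mapsto(q(x):\hat q(x):x^\alpha)$ from $(\PP^1)^3$ to $V$ is birational. Indeed, $z$ determines the line through $x$, and $z/u$, which is homogeneous of degree one in $x$, then determines $x$. This map pulls back the hyperplanes to our linear system. A general hyperplane section of $V$ is thus a smooth surface with trivial canonical bundle that is birational to $S$. It is isomorphic to $S$ by F5, and F3 gives the result. \hfill $\Box$ \\

We return to Sub-lemma \ref{sl1}. Let $h_i$ be the class of a fibre of $x_i:S\to\PP^1$. These fibres are connected curves of arithmetic genus one, so $h_i$ is primitive and $|h_i|$ is this pencil. We have
$$h_i^2=0,\qquad h_i\cdot h_k=2\quad(i\neq k),\qquad h_i\cdot E=h_i\cdot F=0 .$$
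So $h_1,h_2,h_3,E,F$ are independent. By F4, the rational parameters for which $S$ has geometric Picard number exactly $5$ are Zariski dense.

Consider the three numbers $C_\alpha C_{(2,2,2)-\alpha}/C_{111}^2$, for $\alpha\neq(1,1,1)$, and the two numbers
$$C_{210}C_{021}C_{102}/C_{111}^3,\qquad C_{120}C_{012}C_{201}/C_{111}^3 .$$
For $j=1,\dots,m$ in turn, choose rational parameters for the pair $(\rho_j,\tau_j)$ such that the Picard number is $5$, and such that these five numbers are nonzero, distinct, and different from those of the earlier surfaces. This defines $S_j$, $E_j$ and $F_j$. It remains to prove (2). Let $S$ and $S'$ be two of the chosen surfaces, possibly equal, and let $\phi:S\to S'$ be an isomorphism over $\C$ that carries $E\cup F$ onto $E'\cup F'$.

\medskip

Suppose first that $\phi^*$ sends the classes $h'_i$ to the classes $h_i$, in some order. We claim that $S$ and $S'$ have the same index $j$ and that $\phi$ is the identity. In this case $\phi$ is induced by an automorphism of $(\PP^1)^3$ preserving $\{o,o'\}$. Such automorphisms form the group $(\C^*)^3\rtimes(\mathfrak S_3\times\Z/2)$, where $\Z/2$ inverts all the coordinates. Our five numbers are unchanged by the torus and by rescaling $f$. The group $\mathfrak S_3\times\Z/2$ permutes them faithfully: $\mathfrak S_3$ permutes the first three in the natural way, while the inversion fixes these and exchanges the last two. So the indices agree and $\phi$ lies in the torus. Comparing the cubic terms of $f$ shows that $\phi$ is a homothety. Comparing the quadratic and cubic terms then gives $\phi=1$.

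In the general case, let $L:=\bigoplus\Z h_i$. This lattice is the whole orthogonal complement of $E$ and $F$ in $\mathrm{Pic}(S_\C)$. Indeed, it has finite index there and discriminant $16$. If the index were not $1$, then one of the classes $h_i/2$, $(h_i+h_k)/2$, $(h_1+h_2+h_3)/2$ would be integral. The first is excluded because $h_i$ is primitive, and the others have odd square. Consequently $\phi^*L'=L$.

The involution $\sigma_i$ also preserves $L$. It fixes $h_k$ and $h_l$, where $\{i,k,l\}=\{1,2,3\}$, and it is not the identity on $L$ by the case already treated. So it acts on $L$ as the reflection along $h_k+h_l-h_i$. With $H:=h_1+h_2+h_3$, this gives
$$\sigma_i^*H=H+2(h_k+h_l-h_i).$$
Write $\phi^*H'=\sum d_ih_i$. After composing $\phi$ with an element of $W$, we may assume that the positive integer $\phi^*H'\cdot H$ is minimal. Then
$$0\le \phi^*H'\cdot(\sigma_i^*H-H)=8d_i .$$
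From $H'^2=12$ we get $d_1d_2+d_1d_3+d_2d_3=3$. Since $H'\cdot L'\subset4\Z$, the $d_i$ all have the same parity. So they all equal $1$, and $\phi^*H'=H$. Each class $\phi^*h'_k=\sum n_ih_i$ now has square $0$ and degree $4$ with respect to $H$. This means that $\sum n_i=\sum n_i^2=1$, so the class is one of the $h_i$. We are in the case already treated, and (2) follows. \hfill $\Box$ \\

Lemma \ref{l1} is now proved. \hfill $\Box$ \\

The second half of the proof constructs a suitable chain. From now on we identify $W$ with the subgroup of $\PGL_2(\Z)$ generated by
$$a:z\mapsto 2-z,\qquad b:z\mapsto \frac{z}{2z-1},\qquad c:z\mapsto -z,$$
and we write $\iota$ for the inclusion. Letting elements of negative determinant act on the upper half-plane through $\bar z$, these are the reflections in the sides of the ideal triangle $(0,1,\infty)$. So F2 justifies the identification. All elements of $W$ are congruent to $1$ modulo $2$. Let $W_0\subset W$ be the subgroup of index two consisting of the words with an even number of letters $c$. It is the free product of the four groups of order two generated by
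$$t_1:=a,\qquad t_2:=b,\qquad t_3:=cac,\qquad t_4:=cbc .$$
Fix a finitely presented group $\Gamma=\langle \xi_1,\dots,\xi_n\mid R_1,\dots,R_l\rangle$ as in F1.

\begin{lem}\label{l2}
There exist a normal subgroup $M\subset W_0$, a chain of length at least $2$, and a computable map $w\mapsto u_w$ from words in the $\xi_i^{\pm1}$ to $W_0$, with the following properties.
\begin{enumerate}
\item The relation of the chain is $\{(p,p')\in W_0\times W_0\mid pM=p'M\}$. The chain has a solution of order two with ends $(t_3,t_3)$.
\item If $w=1$ in $\Gamma$, then $u_w\in M$. If $w\ne1$ in $\Gamma$, then $u_w$ does not commute with $t_3$ modulo $M$.
\end{enumerate}
\end{lem}

\textit{Proof of Lemma \ref{l2}:} A homomorphism $W\to\PGL_2(\Q)$ is admissible as soon as it sends $a,b,c$ to involutions and its image is not virtually solvable. Indeed, conjugation by the image preserves the span of the three matrices of trace zero, and the stabilizer of a nonzero proper subspace of $\mathfrak{sl}_2$ is virtually solvable. This criterion applies to all the homomorphisms in the chains below.

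Call an automorphism of $W_0$ \emph{definable} if its graph is the relation of a chain consisting of injective homomorphisms. The set of definable automorphisms is closed under composition and inversion. Let $U:=\langle t_2,t_3,t_4\rangle$. Let $K$ be the kernel of the homomorphism $U\to(\Z/2)^2$ that sends $t_2,t_3,t_4$ to the three nonzero elements. It is normal in $U$ and contains all commutators. For $g\in U$, let $\beta_g$ be the automorphism of $W_0$ that fixes $U$ pointwise and sends $t_1$ to $gt_1g^{-1}$.

\begin{sublem}\label{sl2}
The permutations of $t_1,\dots,t_4$ are definable, and so is $\beta_g$ for every $g\in K$.
\end{sublem}

\textit{Proof of Sub-lemma \ref{sl2}:} The $t_i$ are the reflections in the sides of the ideal square with vertices $-1,0,1,\infty$. This square is rotated by $r:z\mapsto(1+z)/(1-z)$. Conjugation by $r$ therefore acts by the cycle
$$t_1\mapsto t_3\mapsto t_4\mapsto t_2\mapsto t_1 .$$
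On the other hand $rcr^{-1}$ is the map $z\mapsto 1/z$, which is not in $W$. So $W\cap r^{-1}Wr=W_0$, and the chain $(\iota,r\iota r^{-1}),(\iota,\iota)$ defines this cycle. Its fourth power, the identity of $W_0$, is then definable.

Let $\theta$ be an automorphism of $W$ preserving $W_0$. Appending $(\iota,\iota\circ\theta)$ to a chain that defines the identity shows that $\theta|_{W_0}$ is definable. In particular, the inner automorphisms of $W_0$ are definable. The automorphism $a\mapsto cac$, fixing $b$ and $c$, gives the transposition of $t_1$ and $t_3$. Together with the cycle, it generates all the permutations.

The automorphism $a\mapsto bab$, fixing $b$ and $c$, gives $t_1\mapsto t_2t_1t_2$, $t_3\mapsto t_4t_3t_4$, and fixes $t_2,t_4$. Conjugating by permutations, we obtain for each ordering $(i,j,k)$ of $\{2,3,4\}$ a definable automorphism
$$\alpha_{ijk}:\qquad t_1\mapsto t_it_1t_i,\qquad t_j\mapsto t_kt_jt_k,\qquad t_i\mapsto t_i,\qquad t_k\mapsto t_k .$$
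The composite $\alpha_{ijk}\circ\alpha_{jik}$ conjugates $U$ by $t_k$, and conjugates $t_1$ by $t_kt_jt_kt_i$. Following it with conjugation by $t_k$ yields $\beta_{t_jt_kt_i}$.

Since $\beta_g\circ\beta_{g'}=\beta_{g'g}$, the elements $g$ with $\beta_g$ definable form a subgroup of $U$. It remains to see that the products $t_jt_kt_i$ generate $K$. The Cayley graph of $(\Z/2)^2$, for its three involutions, is the complete graph on four vertices, and $K$ is its fundamental group. This group is generated by the three triangles through the base vertex, which are such products. \hfill $\Box$ \\

We now use one homomorphism that is not injective. Define $\kappa:W\to\PGL_2(\Q)$ by
$$\kappa(a):z\mapsto1/z,\qquad\kappa(b):z\mapsto2-z,\qquad\kappa(c):z\mapsto-z .$$
These are the reflections in the sides of the triangle with vertices $\sqrt{-1}$, $1$, $\infty$. By F2, the kernel $N$ of $\kappa$ is the normal closure in $W$ of $(ac)^2=t_1t_3$. Conjugation by $c$ inverts $t_1t_3$, so $N$ is also the normal closure of this element in $W_0$. The relation of the chain $(\iota,\kappa),(\kappa,\iota)$ is congruence modulo $N$ in $W$.

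Let $\theta$ be definable. Placing this chain between chains for $\theta^{-1}$ and $\theta$, we obtain congruence modulo $\theta(N)$ in $W_0$. The composite of the congruences modulo two normal subgroups is congruence modulo their product. By Sub-lemma \ref{sl2}, for any finite set $\mathcal R\subset K$ we thus obtain a chain whose relation is congruence modulo the normal closure $M$ in $W_0$ of the elements
$$t_1t_2\qquad\text{and}\qquad \beta_g(t_1t_2)=gt_1g^{-1}t_2\quad(g\in \mathcal R).$$
To get a solution with ends $(t_3,t_3)$, take equal entries at each occurrence of $(\iota,\kappa),(\kappa,\iota)$. All other homomorphisms are injective, so every entry of this solution has order two. This gives (1), whatever $\mathcal R$ is. Moreover
\begin{equation}\label{e2}
W_0/M=U/\langle\!\langle\, [g,t_2]\ :\ g\in \mathcal R\,\rangle\!\rangle .
\end{equation}

It remains to choose $\mathcal R$. Put $e:=t_3t_4$ and $J:=\{2^1,2^2,\dots,2^{2n+2}\}$. For $k\in J$ let $y_k:=e^{-k}t_2e^k$. For $0\le i\le n$ let
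$$x_i:=[y_{2^{2i+1}},y_{2^{2i+2}}]\in K.$$
For a word $w$, write $w(x)$ for its value on $x_1,\dots,x_n$. We take
$$\mathcal R:=\{e^kR_\nu(x)e^{-k}\mid k\in J,\ 1\le\nu\le l\},\qquad u_w:=[w(x),x_0].$$
By (\ref{e2}), each $R_\nu(x)$ commutes modulo $M$ with all the $y_k$, and hence with $x_0,\dots,x_n$. If $w=1$ in $\Gamma$, then $w(x)$ is a product of conjugates of the $R_\nu(x)^{\pm1}$ by words in $x_1,\dots,x_n$. So it commutes with $x_0$ modulo $M$, that is, $u_w\in M$.

For the other case, let $\Gamma':=\Gamma*\langle\xi_0\rangle$, with $\xi_0$ of infinite order. Embed $\Gamma'$ by left multiplication in the group $\Lambda$ of permutations of $\Gamma'\times\{0,1\}$. Each $\xi_i$ is a square in $\Lambda$, a square root being $(h,0)\mapsto(h,1)\mapsto(\xi_ih,0)$. Every permutation is a product of two permutations of order at most two. So there are $\epsilon_k\in\Lambda$, for $k\in J$, with
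$$\epsilon_k^2=1,\qquad [\epsilon_{2^{2i+1}},\epsilon_{2^{2i+2}}]=(\epsilon_{2^{2i+1}}\epsilon_{2^{2i+2}})^2=\xi_i\quad(0\le i\le n).$$
Let $\mathbb D:=\langle t_3,t_4\rangle$, an infinite dihedral group. It acts by left translations on the group $\Lambda^{\mathbb D}$ of maps $\mathbb D\to\Lambda$. Define $\psi:U\to\Lambda^{\mathbb D}\rtimes\mathbb D$ to be the identity on $\mathbb D$, and to send $t_2$ to the map with value $\epsilon_k$ at $e^k$ for $k\in J$, and value $1$ elsewhere.

The map $\psi(y_k)$ is supported on $\{e^j\mid j\in J-k\}$, and its value at $1$ is $\epsilon_k$. As $J$ consists of powers of two, $(J-k)\cap(J-k')=\{0\}$ for distinct $k,k'\in J$. Hence $\psi(x_i)$ is supported at $1$, with value $\xi_i$. It follows that $\psi$ kills $\mathcal R$, and so factors through $W_0/M$ by (\ref{e2}). If $w\ne1$ in $\Gamma$, then $\psi(u_w)$ is supported at $1$, with value $[w,\xi_0]\neq1$. Conjugation by $t_3$ moves this support, so $\psi(u_w)$ does not commute with $t_3$. This proves (2). \hfill $\Box$ \\

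We can now finish the proof of Theorem \ref{t1}. Take $M$ and the chain given by Lemma \ref{l2}. Let $\mathcal X$ be the family that Lemma \ref{l1} attaches to this chain, and let $\mathcal A$ be given by F7. We have $u_w\in M$ if and only if $w=1$ in $\Gamma$, which proves (1). If $\gamma\in M$, a solution with ends $(\gamma,1)$ gives an isomorphism $X_1\simeq X_\gamma$ over $\Q$, which proves (2). Finally, a Morita equivalence between $A_1$ and $A_\gamma$ over $\C$ gives an equivalence $D(X_1)\simeq D(X_\gamma)$. Any such equivalence forces $\gamma=pp'^{-1}$ with $pM=p'M$, so that $\gamma\in M$. This proves (3). \hfill $\Box$ \\

To state the consequences, we give a projective variety by its equations. We give a smooth and proper dg-algebra as a homotopy retract, as in F7, that is, by a finitely generated semifree dg-algebra together with an endomorphism that is idempotent up to homotopy. Fix such data over $R$ for $\mathcal X$ and $\mathcal A$. The data for $X_\gamma$ and $A_\gamma$ are then computed by substituting $\gamma$. Theorem \ref{t1} therefore has the following immediate corollary.

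\begin{cor}\label{c1}
Let $k$ be a subfield of $\C$, for instance $\Q$ or $\overline\Q$. There are a smooth and proper dg-algebra $A_1$ and a smooth projective variety $X_1$, both over $\Q$, for which none of the following questions can be decided by an algorithm.
\begin{enumerate}
\item Is a given smooth and proper $\Q$-dg-algebra Morita equivalent to $A_1$ over $k$?
\item Is a given smooth projective $\Q$-variety derived equivalent to $X_1$ over $k$?
\item Is a given smooth projective $\Q$-variety isomorphic to $X_1$ over $k$?
\end{enumerate}
\end{cor}

We end with rings of definition. They exist by \cite{to}, but up to Morita equivalence one cannot tell when a smaller one will do.

\begin{cor}\label{c2}
No algorithm decides whether a smooth and proper dg-algebra over $\Q(i)$ is Morita equivalent to one defined over $\Q$. No algorithm decides whether a smooth projective variety over $\Q(i)$ has a model over $\Q$.
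\end{cor}

\textit{Proof:} Put $t:=t_3$. In the coordinate $z+1$ it is the matrix $\mathrm{diag}(-1,1)$. Let $v$ be the rational matrix given in this coordinate by $\left(\begin{smallmatrix}0&1\\-2&0\end{smallmatrix}\right)$, and let $\delta:=1+iv\in\PGL_2(\Q(i))$. Its complex conjugate is $\bar\delta=t\delta t$.

We claim that if $g$ and $\delta g\delta^{-1}$ both lie in $W$, then $g=1$. Both elements are real, so $g$ commutes with $\delta^{-1}\bar\delta$. This element is represented by $3-2iv$, so it is semisimple, nontrivial, and not of order two. Hence $g$ is represented by a rational linear combination of $1$ and $v$. Since $v^2=-2$, it has positive determinant and fixes a point of the upper half-plane. The orientation-preserving elements of $W$ belong to the principal congruence subgroup of level $2$, which acts freely there. So $g=1$.

For a word $w$, put $u:=u_w$ and $\gamma:=u\delta$. Suppose first that $w=1$ in $\Gamma$. Then $u\in M$, and $X_\gamma\simeq X_\delta$ over $\Q(i)$. The solution of order two with ends $(t,t)$ is an involution of the $\Q$-scheme $\mathcal X$ that carries $X_\delta$ to its conjugate $X_{\bar\delta}$. This is a Galois descent datum, and it is effective because $X_\delta$ is projective. So $X_\gamma$ has a model over $\Q$, and $A_\gamma$ is Morita equivalent to a dg-algebra defined over $\Q$.

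Conversely, suppose that either of these two conclusions holds. Then $D(X_\gamma)\simeq D(X_{\bar\gamma})$ over $\C$. By Lemma \ref{l1}, there are $p,p'\in W_0$ with $pM=p'M$ and $ut\delta t=pu\delta p'^{-1}$. This can be rewritten as
$$\delta\,(tp')\,\delta^{-1}=t\,u^{-1}pu .$$
The claim gives $p'=t$ and $p=utu^{-1}$. So $u$ commutes with $t$ modulo $M$, and $w=1$ in $\Gamma$ by Lemma \ref{l2}. Either algorithm would therefore solve the word problem of $\Gamma$. \hfill $\Box$

\end{document}
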